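\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
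\numberwithin{equation}{section}

\title{Ramified descent and $R$-equivalence on quadric bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a rationally connected variety over a number field $K$. If two rational points of $X$ can be joined by a chain of rational curves over every completion of $K$, can they be so joined over $K$? Assuming the finiteness of Tate--Shafarevich groups of hyperelliptic Jacobians, we prove that they can when $X$ is any smooth quadric bundle of relative dimension at least $3$ over a projective space, or a general one of relative dimension $2$. In fact the map $X(K)/R\to\prod_vX(K_v)/R$ is bijective, so $X(K)/R$ is finite. There is no bound on the dimension of the base or on the degree of the discriminant. The rational curves come from ramified descent on auxiliary Kummer varieties.
\end{abstract}

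\section{Introduction}

Let $X$ be a smooth projective rationally connected variety over a number field $K$. The descent method of Colliot-Th\'el\`ene and Sansuc addresses two problems about $X$. One is to find the closure of $X(K)$ in $X(\A_K)$. The other is to find the set $X(K)/R$ of rational points up to $R$-equivalence, that is, up to chains of $K$-morphisms $\P^1\to X$. Demeio \cite{De1} studies the first problem by descent along \emph{ramified} covers, for which infinitely many twists come into play. In this paper we exploit this abundance of twists to attack the second problem.

Over the completions of $K$ much is known. By Koll\'ar \cite{Ko99} each set $X(K_v)/R$ is finite, and by Koll\'ar and Szab\'o \cite{KS} almost all of them have a single element. So the target of the map
\begin{equation}\label{Eq:loc}
X(K)/R\longrightarrow\prod_vX(K_v)/R
\end{equation}
is finite. The source is far less well understood (see e.g.\ \cite{Wi}).

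\begin{question}\label{Q}
Is $X(K)/R$ finite? When is \eqref{Eq:loc} a bijection?
\end{question}

Finiteness is known for linear algebraic groups \cite{CTS77,Gi}, for some rational surfaces and intersections of two quadrics \cite{CTSSD,CTSk87}, and, on a dense open subset, for complete intersections of very large dimension \cite{Zh}. These results rely on a group structure or on equations whose degree is small compared with the number of variables. The difficulty in general is to produce rational curves defined over $K$: deformation theory only yields them over fields such as $K_v$.

We answer Question \ref{Q} for quadric bundles of arbitrary degree, under the following case of the Tate--Shafarevich conjecture.
\begin{quote}
$(\Sha)$\quad If $J$ is the Jacobian of a hyperelliptic curve over $K$ with a rational Weierstrass point, then the $2$-primary part of $\Sha(J/K)$ is finite.
\end{quote}
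By a \emph{quadric bundle of rank $r$} over $\P^m$ we mean the zero locus $X\subset\P(\cE)$ of a generically nondegenerate quadratic form $q$, with values in a line bundle, on a vector bundle $\cE$ of rank $r$. We write $\pi:X\to\P^m$ for the projection, $\Delta\subset\P^m$ for the discriminant divisor, and $Z\subset\P^m$ for the locus where $q$ has rank at most $2$.

\begin{theorem}\label{Thm:main}
Assume $(\Sha)$. Let $X\to\P^m_K$, $m\geq1$, be a quadric bundle of rank $r\geq4$ with $X$ smooth. If $r=4$, assume also that $\Delta$ is irreducible over $K$ and that $Z$ has codimension at least $3$. Then \eqref{Eq:loc} is a bijection. In particular, $X(K)/R$ is finite.
\end{theorem}

Since $R$-equivalence is a birational invariant, the theorem applies to several classical families.

\begin{corollary}\label{Cor:examples}
Assume $(\Sha)$. The map \eqref{Eq:loc} is a bijection for:
\begin{enumerate}
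\item[(i)] smooth hypersurfaces of bidegree $(d,2)$ in $\P^m\times\P^n$, for all $d,m\geq1$ and $n\geq4$;
\item[(ii)] smooth intersections of two quadrics in $\P^n$ with a rational point, if $n\geq6$, or if $n=5$ and the discriminant of the pencil is irreducible;
\item[(iii)] smooth cubic fourfolds that contain a $K$-plane with smooth discriminant sextic.
\end{enumerate}
\end{corollary}

We stress that Theorem \ref{Thm:main} is conditional, and that it covers neither conic bundles nor quadric surface bundles with reducible discriminant. Hypothesis $(\Sha)$ is used exactly once, at the end of Section \ref{Sec:twist}.

The proof first reduces to a bundle of rank $4$ over $\P^1$ that has a section over every $K_v$. It need not have a section over $K$: the obstruction is an everywhere locally trivial Brauer class on a hyperelliptic curve. We show that this class can be killed by rational base changes that keep track of two given points.

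\begin{theorem}\label{Thm:line}
Assume $(\Sha)$. Let $q$ be a quadratic form of rank $4$ over $K(t)$ whose discriminant is, up to squares, an irreducible polynomial of even degree. Suppose that $q$ is isotropic over $K_v(t)$ for every place $v$. Then there are nonconstant $\phi_0,\phi_\infty\in K(u)$ such that $\phi_0^*q$ and $\phi_\infty^*q$ are isotropic over $K(u)$, and
\[
\phi_0(\infty)=0,\qquad \phi_\infty(\infty)=\infty,\qquad \phi_0(0)=\phi_\infty(0).
\]
The last value can be chosen outside any given finite set.
\end{theorem}

The essential base changes have the shape $t=t_1+du^2$. They are ramified at the two points to be joined, so these points lift whatever $d$ is. This leaves us free to vary $d$. The base change succeeds as soon as the twist by $d$ of a certain $2$-covering of a Jacobian has a rational point. These twists are those of a ramified double cover of a Kummer variety, and we look for a good one following Swinnerton-Dyer's method \cite{SSD,HS}. The results of \cite{HS} do not apply, because our $2$-torsion module is reducible and its Galois group is constrained. We therefore twist by pairs of primes, chosen so that a pair acts on the Selmer group through an alternating form of rank $2$ that we can prescribe.

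\paragraph{Structure of the paper}
Section \ref{Sec:notation} fixes notation and recalls standard facts. Section \ref{Sec:twist} carries out the ramified descent. In Section \ref{Sec:line} we deduce Theorem \ref{Thm:line}, and in Section \ref{Sec:main} we prove Theorem \ref{Thm:main} and Corollary \ref{Cor:examples}. Appendix \ref{App:A} collects three elementary lemmas, and Appendix \ref{App:B} discusses earlier work and the origin of the ideas we use.

\section{Notation}\label{Sec:notation}

\paragraph{Fields}
Throughout, $K$ is a number field and $\Gamma_k$ is the absolute Galois group of a field $k$. A local field is a finite extension of some $K_v$. Valuations are normalised, and a finite place is \emph{odd} if it does not divide $2$. Hilbert symbols $(\cdot,\cdot)_v$ and Legendre symbols $[\,\cdot\,/\mathfrak Q]$ take values in $\F_2$. For $\nu\in\F_2^n$ we write $|\nu|\in\F_2$ for the sum of its coordinates, and $\one=(1,\dots,1)$.

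Chebotarev's theorem, applied to the compositum of $N$ with a ray class field, gives the following.

\begin{lemma}\label{Lem:CFT}
Let $N/K$ be finite Galois, and let $\Sigma$ be a finite set of places containing the archimedean ones and those ramified in $N$. Suppose that $(c_v)\in\prod_{v\in\Sigma}K_v^*$ has trivial Artin symbol in $\Gal(N/K)^{ab}$. Then there are $c\in K^*$ and a place $\mathfrak q\notin\Sigma$, totally split in $N$, such that $c/c_v$ is a square for $v\in\Sigma$, $c$ has valuation $1$ at $\mathfrak q$, and $c$ is a unit at all other places.
\end{lemma}

\paragraph{Brauer groups and quadratic forms}
Let $k$ have characteristic $0$. We write $(a,b)$ for the class of a quaternion algebra, and say that $\alpha\in\Br k$ is \emph{split by $\sqrt F$} if it vanishes in $\Br k(\sqrt F)$. A form of rank $4$ and discriminant $F$ is similar to some $\langle1,-a,-b,abF\rangle$. It is isotropic over an extension of $k$ if and only if $\alpha=(a,b)$ is split by $\sqrt F$ over that extension (see e.g.\ \cite{CTSk93}). This criterion is unchanged if we add to $\alpha$ a class $(F,h)$.

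\begin{lemma}\label{Lem:Licht}
Let $k$ be a local field, $F\in k(t)^*$ and $\alpha\in\Br k(t)[2]$. Then $\alpha$ is split by $\sqrt F$ if and only if $\alpha(P)=0$ for almost all closed points $P\in\P^1_k$ at which $F(P)$ is a square in $k(P)$. In particular, a nondegenerate form of rank $4$ over $k(t)$ is isotropic if its specialisations at almost all closed points are.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose it holds, and let $C$ be the smooth projective curve with function field $k(t)(\sqrt F)$. A quadratic extension of local fields kills the $2$-torsion of the Brauer group, so $\alpha$ vanishes at almost all closed points of $C$. A ramified class is nonzero at infinitely many closed points. Hence $\alpha\in\Br C$, and by continuity it vanishes at every closed point. Such a class is zero, by Lichtenbaum \cite{Li} if $k$ is $p$-adic, by Witt \cite{Witt} if $k$ is real, and by Tsen's theorem if $k$ is complex.
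\end{proof}

\paragraph{$R$-equivalence}
In characteristic $0$, a birational morphism of smooth projective varieties induces a bijection on $R$-equivalence classes \cite[Proposition 10]{CTS77}. A smooth quadric of positive dimension has at most one class. If $X$ is smooth, projective and rationally connected over a local field $k$, then the classes in $X(k)$ are open \cite[Corollary 1.5]{Ko99}, and two points in the same class are the images of $0$ and $\infty$ under a $k$-morphism $h:\P^1\to X$ with $h^*T_X$ ample \cite[Theorem 23]{Ko04}.

\section{Ramified descent for hyperelliptic Jacobians}\label{Sec:twist}

\subsection{Statement}

Let $g\in K[x]$ be monic and irreducible of degree $n$, with set of roots $\Omega\subset\overline K$. Let $L=K[x]/(g)$ and let $\xi\in L$ be the class of $x$. For $z\in L$ and $\theta\in\Omega$, let $z_\theta$ be the image of $z$ under $\xi\mapsto\theta$. For $b\in L^*$ put
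\[
\alpha_b=\cores_{L(x)/K(x)}(b,x-\xi)\in\Br K(x).
\]

\begin{definition}
The pair $(g,b)$ is \emph{in block form} if $\Omega$ has a $\Gamma_K$-stable partition into blocks of six elements, such that the Galois group of $g$ contains the product of the alternating groups of the blocks, and $b_\theta$ depends only on the block of $\theta$.
\end{definition}

In this case $n$ is even and $\Nm_{L/K}b$ is a square. Thus $\alpha_b=\cores(b,1-\xi/x)$ is unramified away from $g=0$ and vanishes at $\infty$. We attach to $(g,b)$ the Galois extension
\[
N=K\bigl(\sqrt{-1},\ \theta,\ \sqrt{\theta-\theta'},\ \sqrt{b_\theta}\ :\ \theta,\theta'\in\Omega\bigr).
\]
An odd place $w$ is \emph{nodal} if it splits totally in $N$, the polynomial $g$ is $w$-integral and separable modulo $w$, and $w(g(0))=1$.

\begin{theorem}\label{Thm:twist}
Assume $(\Sha)$. Let $(g,b)$ be in block form and let $w$ be a nodal place. Suppose that for each place $v$ we are given $d_v\in K_v^*$ such that $\alpha_b$ is split by $\sqrt{d_vxg}$ over $K_v(x)$. Let $S$ be a finite set of places with $w\notin S$. Then there is $d\in K^*$, with $d/d_v$ a square for all $v\in S$, such that $\alpha_b$ is split by $\sqrt{dxg}$ over $K(x)$.
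\end{theorem}

The proof takes up the rest of this section. We may assume that $b$ is not a square. Since $b$ is a square at $w$, we may take $d_w=1$. Fix a finite set of places $\Sigma\supset S\cup\{w\}$, outside which all places are odd and all the $\theta$, $\theta-\theta'$ (for $\theta\neq\theta'$) and $b_\theta$ are units.

\subsection{Selmer groups}

Let $J_d$ be the Jacobian of $y^2=dxg(x)$. We recall explicit $2$-descent \cite{Sch}. For $k\supset K$, the group $H^1(k,J_d[2])$ is the kernel of the norm on the square classes of $k\times(L\otimes k)$. Dropping the first factor, we identify it with the square classes of $L\otimes k$. The Kummer map sends $(x,y)-\infty$ to $d(x-\xi)$. For a Weierstrass point $(\theta,0)$ with $\theta\in\Omega\cap k$, the $\theta$-component is to be replaced by $\theta g'(\theta)$. In particular the point $(0,0)$ has class
\[
\delta_d=-d\xi.
\]
The local Tate pairing is $\langle y,z\rangle_v=(\Nm y,\Nm z)_v+\sum_{v'\mid v}(y,z)_{v'}$. The image $W_v(d)$ of $J_d(K_v)$ is its own orthogonal complement. We write $\Sel_d\subset L^*/L^{*2}$ for the $2$-Selmer group, and use four standard facts.

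\begin{enumerate}
\item[(S1)] The class $\alpha_b$ is split by $\sqrt{dxg}$ over $k(x)$ if and only if $b$ lies in the image of $J_d(k)$. Indeed $\alpha_b$ vanishes at $\infty$ and represents the image of $b$ in $H^1(k,J_d)$, which is the Brauer group of the curve modulo constants \cite{CV}.

\item[(S2)] Let $v\notin\Sigma$. If $v(d)$ is even, then $W_v(d)$ is the group of unramified classes. If $v(d)$ is odd, then inertia acts by $-1$ on the $2$-adic Tate module. So $W_v(d)$ is the image of $J_d(K_v)[2]$, and it contains no nontrivial unramified class.

\item[(S3)] Let $w(d)$ be even. At $w$ the curve has an irreducible reduction with one node, of thickness $2$, so the component group is $\Phi=\Z/2$. The Kummer class of a point of the identity component is unramified, while $\delta_d$ is ramified at $w$. Hence $\Sel_d=\Sel_d^0\oplus\langle\delta_d\rangle$, where $\Sel_d^0$ is the subgroup of classes unramified at $w$.

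\item[(S4)] For a nonsquare $\varpi\in K^*$ one has, by \cite[Theorem 5.11]{Yu} (see also \cite{Mo}),
\[
\dim\Sel_{d\varpi}-\dim\Sel_d\equiv\sum_v\dim J_d(K_v)/\Nm J_d(K_v(\sqrt\varpi))\pmod 2.
\]
\end{enumerate}

\subsection{Everywhere locally soluble twists}

We first find twists with $b\in\Sel_d$. This is the ramified descent problem of \cite{De1}, for the double cover of the Kummer variety attached to $b$. In general it is subject to a Brauer--Manin obstruction. Part (i) of the next lemma shows that for a pair in block form there is none.

Call a place $\mathfrak p\notin\Sigma$ \emph{admissible} if $b$ is a square in $L\otimes K_{\mathfrak p}$.

\begin{lemma}\label{Lem:adm}
\begin{enumerate}
\item[(i)] Every ray class of $K$ contains infinitely many admissible primes.
\item[(ii)] If $z\in L^*/L^{*2}$ is different from $1$ and $b$, there are infinitely many admissible primes at which $z$ is not a square.
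\end{enumerate}
\end{lemma}

\begin{proof}
An unramified class $z$ is a square at a prime with Frobenius $\sigma$ if and only if, for each $\theta$, the least positive power of $\sigma$ fixing $\theta$ also fixes $\sqrt{z_\theta}$. Consider a cycle of blocks under $\sigma$, of length $\ell$. If $\sigma^\ell$ acts on these blocks with only even cycles, then the condition holds for $z=b$ and every $\theta$ in them, since $\sigma^{2\ell}$ fixes $\sqrt{b_\theta}$. The cycle types $(6)$ and $(2,4)$ have opposite signs. So we can always reach this situation by multiplying $\sigma$ by an even permutation of one block of the cycle.

(i) Take $\sigma\in\Gamma_K$ with the required image in the ray class group, and correct it as above on every cycle of blocks. A product of copies of $A_6$ is perfect, so the correction lifts to the commutator subgroup of $\Gamma_K$ and does not change the ray class. Now apply Chebotarev's theorem.

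(ii) Fix $\theta$. There is $\sigma\in\Gamma_{K(\theta)}$ that fixes $\sqrt{b_\theta}$ and moves $\sqrt{z_\theta}$. On the block of $\theta$ the condition for $b$ holds already. Correct $\sigma$ on the other cycles of blocks. The correction lifts to the commutator subgroup of $\Gamma_{K(\theta)}$, so it fixes both square roots. Again we conclude by Chebotarev's theorem.
\end{proof}

Let $E\subset L^*/L^{*2}$ be the finite group of classes that become squares in $N(\sqrt\theta:\theta\in\Omega)$. Its elements are unramified outside $\Sigma$. For each $z\in E\setminus\{1,b\}$ fix an admissible prime $\mathfrak p_z$ at which $z$ is not a square. Let $\cD$ be the set of $d\in K^*$ such that:
\begin{itemize}
\item $d/d_v$ is a square for $v\in\Sigma\setminus\{w\}$, and $w(d)$ is even;
\item the places outside $\Sigma$ where $d$ has odd valuation are admissible, and include all the $\mathfrak p_z$.
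\end{itemize}
For $d\in\cD$, let $\Sigma_d$ be the union of $\Sigma$ and these places, and put $M_d=N(\sqrt d)$.

\begin{lemma}\label{Lem:D}
\begin{enumerate}
\item[(i)] For $d\in\cD$ we have $b\in\Sel^0_d$. If $z\in\Sel_d^0$ and some $z_\theta$ is a square in $M_d$, then $z\in\{1,b\}$.
\item[(ii)] There is $d\in\cD$ with $\dim\Sel_d$ even.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first claim follows from (S1) and (S2). By (S2) at the primes $\mathfrak p_z$ we have $E\cap\Sel_d=\{1,b\}$. If $z_\theta$ is a square in $M_d$, then $z_\theta$ or $dz_\theta$ is a square in $N$. So $z$ or $z\delta_d$ lies in $E\cap\Sel_d$. The second case is impossible, because $z\delta_d$ is ramified at $w$.

(ii) By Lemma \ref{Lem:adm}(i), there is $d$ with the prescribed square classes at $\Sigma$ whose divisor outside $\Sigma$ consists of the $\mathfrak p_z$ and one more admissible prime. So $\cD\neq\emptyset$.

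Given $d\in\cD$, apply Lemma \ref{Lem:CFT} to $N$ and $\Sigma_d$, with $c_w$ a nonsquare unit and $c_v=1$ for $v\neq w$. We obtain $\varpi\in K^*$ and a place $\mathfrak q$ totally split in $N$, and $d\varpi\in\cD$. In (S4), the term at $\mathfrak q$ is $\dim J_d(K_{\mathfrak q})/2=n$, which is even. The term at $w$ is $\dim\hat H^0(\Z/2,\Phi)=1$, since the identity component is cohomologically trivial in unramified extensions. All other terms vanish. So $\Sel_d$ and $\Sel_{d\varpi}$ have dimensions of opposite parity.
\end{proof}

\subsection{Twisting by a pair of primes}

The next lemma is a variant of Shafarevich's pigeonhole argument \cite[Theorem 9.3.2]{NSW}.

\begin{lemma}\label{Lem:pair}
Let $M/K$ be finite Galois with group $G$, and let $\Sigma'$ be a finite set of places of $K$ containing all places that are not odd. Let $M'/M$ be a finite multiquadratic extension unramified outside $\Sigma'$. Let $\sigma\in\Gal(M'/M)$, and let $a_h\in\F_2$ for $h\in G\setminus\{1\}$. Then there are primes $\mathfrak Q,\mathfrak Q'$ of $M$ and $\eta\in M^*$ such that:
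\begin{enumerate}
\item[(i)] $\mathfrak Q$ and $\mathfrak Q'$ have Frobenius $\sigma$, and lie over distinct places of $K$ outside $\Sigma'$ that split totally in $M$;
\item[(ii)] $(\eta)=\mathfrak Q'\mathfrak Q^{-1}$, and $\eta$ is a square at all places above $\Sigma'$;
\item[(iii)] $[h\eta/\mathfrak Q]=a_h$ and $[h\eta/\mathfrak Q']=a_{h^{-1}}$ for all $h\neq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the primes $\mathfrak Q_i$ below are taken over distinct totally split places $\mathfrak p_i\notin\Sigma'$. Fix $\mathfrak Q_0$ with Frobenius $\sigma$. By Dirichlet's theorem we can choose successively primes $\mathfrak Q_1,\mathfrak Q_2,\dots$ and generators $\eta_j$ of $\mathfrak Q_j\mathfrak Q_0^{-1}$ with the following properties. Each $\eta_j$ is a square above $\Sigma'$. Its square classes above $\mathfrak p_0$ do not depend on $j$. Finally, writing $s_i(h)=[h\eta_i/\mathfrak Q_i]$,
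\[
[h\eta_j/\mathfrak Q_i]=s_i(h)+a_h\qquad(1\leq i<j,\ h\neq1).
\]
By Artin reciprocity all the $\mathfrak Q_j$ have Frobenius $\sigma$. Pick $i<j$ with $s_i=s_j=s$, and put $\mathfrak Q=\mathfrak Q_i$, $\mathfrak Q'=\mathfrak Q_j$, $\eta=\eta_j/\eta_i$.

Only the last equality in (iii) needs proof. Hilbert reciprocity for the pairs $(h\eta_i,\eta_i)$ and $(h\eta_i,\eta_j)$ gives
\[
s(h)+s(h^{-1})=\kappa_h=[h\eta_i/\mathfrak Q_j]+[h^{-1}\eta_j/\mathfrak Q_i],
\]
where $\kappa_h$ is the contribution of the places above $\mathfrak p_0$, which is the same for both pairs. Hence $[h\eta_i/\mathfrak Q_j]=s(h)+a_{h^{-1}}$, as required.
\end{proof}

For $z\in L^*$ and $\sigma\in\Gamma_N$, define $z(\sigma)\in\F_2^\Omega$ by $\sigma\sqrt{z_\theta}=(-1)^{z(\sigma)_\theta}\sqrt{z_\theta}$. The map $\sigma\mapsto z(\sigma)$ is a $\Gamma_K$-equivariant homomorphism.

\begin{proposition}\label{Prop:move}
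Let $d\in\cD$ and $\sigma\in\Gamma_{M_d}$. Let $A$ be an invertible block-diagonal $\Omega\times\Omega$ matrix over $\F_2$ with $A\one=A^T\one=\xi(\sigma)$, and put $B=A^{-1}+(A^T)^{-1}$. There is $d'\in\cD$ with the following properties.
\begin{enumerate}
\item[(i)] If $B$ has rank $2$ and $z_1(\sigma)^TBz_2(\sigma)=1$ for some $z_1,z_2\in\Sel_d$, then $\dim\Sel_{d'}=\dim\Sel_d-2$.
\item[(ii)] If $B=0$, then $\dim\Sel_{d'}=\dim\Sel_d$. Moreover, for each $z\in\Sel_d^0$ there are $z'\in\Sel^0_{d'}$ and $\tau\in\Gamma_N$ with $z'(\tau)\in A^{-1}z(\sigma)+\F_2\one$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $M=M_d$, and let $D$ be the diagonal matrix with entries $\xi(\sigma)$. The block-diagonal matrix $a=A+D$ has zero row and column sums. By Lemma \ref{Lem:linear}(i) we can write $a=\sum_{h\neq1}a_h(h-1)$, where $h\in\Gal(M/K)$ acts as a permutation matrix. Apply Lemma \ref{Lem:pair} with $\Sigma'=\Sigma_d$, and with $M'$ generated by the $\sqrt{z_\theta}$ for $z\in\Sel_d$ and $\theta\in\Omega$. Note that $M'$ contains all the $\sqrt\theta$. Let $\mathfrak p,\mathfrak p'$ be the places below $\mathfrak Q,\mathfrak Q'$, and put
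\[
d'=d\cdot\Nm_{M/K}\eta.
\]
Then $d'\in\cD$, and $W_v(d')=W_v(d)$ for $v\neq\mathfrak p,\mathfrak p'$.

\emph{Coordinates.} Use $\mathfrak Q$ to identify $L\otimes K_{\mathfrak p}$ with $K_{\mathfrak p}^\Omega$, and let $\epsilon$ be a nonsquare unit of $K_{\mathfrak p}$. A local class is uniquely of the form $y=(d')^{\nu}\epsilon^{\mu}$ with $\nu,\mu\in\F_2^\Omega$. Put
\[
\rho(y)=\nu+|\nu|\one,\qquad e(y)=\mu+D\rho(y).
\]
As $n$ is even, $\nu\mapsto\nu+|\nu|\one$ is an involution, so $(\rho,e)$ is a system of coordinates. The unramified classes are those with $\rho=0$. Since $-1$ is a square at $\mathfrak p$ and $D$ is symmetric,
\[
\langle y,z\rangle_{\mathfrak p}=\rho(y)\cdot e(z)+\rho(z)\cdot e(y).
\]
The differences of the roots are squares at $\mathfrak p$. So the Kummer class of $(\theta,0)$ on $J_{d'}$ has component $\theta$ at $\theta$ and component $d'$ at every other root. For this class $\rho$ is the basis vector at $\theta$, and $e=0$. By (S2) it follows that $W_{\mathfrak p}(d')=\{e=0\}$. In the same way $\mathfrak Q'$ gives coordinates $(\rho',e')$ at $\mathfrak p'$, with the same matrix $D$.

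\emph{New classes.} For $\theta\in\Omega$, let $\eta^{(\theta)}\in L^*$ be the element whose conjugate at $\theta$ is $\Nm_{M/K(\theta)}\eta$. Its conjugate at $\theta'$ is $\prod_{h\theta=\theta'}h\eta$. At $\mathfrak Q$ the square class of $d'$ is $\eta\,\epsilon^{\sum a_h}$. Thus for $\eta^{(\theta)}$ the vector $\nu$ is the basis vector at $\theta$, and $\mu=a\nu$. At $\mathfrak Q'$ the same holds with $a^T$ in place of $a$. Recall that $a\one=a^T\one=0$. Taking products of the $\eta^{(\theta)}$, we obtain a homomorphism $c:\F_2^\Omega\to L^*/L^{*2}$ such that
\[
(\rho,e)(c(T))=(T,AT),\qquad(\rho',e')(c(T))=(T,A^TT).
\]
Each $c(T)$ is a square at the places of $\Sigma_d$ and is unramified outside $\mathfrak p,\mathfrak p'$.

\emph{The new Selmer group.} Let $\Sel^{\mathfrak p}$ be the group of classes that lie in $W_v(d)$ for all $v\neq\mathfrak p$. For $y\in\Sel^{\mathfrak p}$, reciprocity against the classes $c(T)$ gives $e'(y)=e(y)+A^T\rho(y)$. Every element of $\Sel_{d'}$ is uniquely of the form $y\,c(T)$ with $y\in\Sel^{\mathfrak p}$. Such a product lies in $\Sel_{d'}$ exactly when
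\[
e(y)+AT=0\quad\text{and}\quad e(y)+A^T\rho(y)+A^TT=0.
\]
Therefore $y\mapsto y\,c(A^{-1}e(y))$ is an isomorphism
\begin{equation}\label{Eq:newSel}
\{y\in\Sel^{\mathfrak p}:\rho(y)=Be(y)\}\xrightarrow{\ \sim\ }\Sel_{d'}.
\end{equation}
Note also that $\Sel_d=\{y\in\Sel^{\mathfrak p}:\rho(y)=0\}$, and that $e(z)=z(\sigma)$ for $z\in\Sel_d$.

In case (i), reciprocity against $z_1$ and $z_2$ shows that $\rho(y)$ is orthogonal to $z_1(\sigma)$ and $z_2(\sigma)$ for all $y\in\Sel^{\mathfrak p}$. No nonzero vector in the image of $B$ has this property. So the left side of \eqref{Eq:newSel} is $\{z\in\Sel_d:Bz(\sigma)=0\}$, which has codimension $2$ in $\Sel_d$.

In case (ii), the left side of \eqref{Eq:newSel} is $\Sel_d$. We take $z'=z\,c(A^{-1}z(\sigma))$, and for $\tau$ a generator of tame inertia at $\mathfrak Q$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:twist}}

By Lemma \ref{Lem:D}(ii), we can choose $d\in\cD$ with $\dim\Sel_d$ even and as small as possible. We claim that $\dim\Sel_d=2$. Suppose not, so that $\dim\Sel_d^0/\langle b\rangle\geq2$.

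The inertia groups above $w$ lie in $\Gamma_{M_d}$. Every $z\in\Sel_d^0$ vanishes on them, while the values of $\xi$ on them include all the basis vectors of $\F_2^\Omega$. So we may alter any $\sigma\in\Gamma_{M_d}$ to give $\xi(\sigma)$ an arbitrary value, without changing $z(\sigma)$ for $z\in\Sel_d^0$. The only constraint on the invertible block-diagonal matrix $A$ in Proposition \ref{Prop:move} is then $A\one=A^T\one$.

Fix a block $\Omega_1$. We take $A$ to be the identity on all other blocks. For $z\in\Sel_d^0$, let $\bar z:\Gamma_{M_d}\to\F_2^{\Omega_1}$ be the restriction of $z(\cdot)$ to this block. By Lemma \ref{Lem:D}(i), $\bar z=0$ if and only if $z\in\langle b\rangle$. Call $z$ \emph{large} if the image of $\bar z$ has at least four elements.

We may assume that $\Sel_d^0$ contains a large class. Indeed, choose $z$ and $\sigma$ with $\bar z(\sigma)\neq0$. By Lemma \ref{Lem:linear}(iii), there is a symmetric $A$ such that $A^{-1}z(\sigma)$ is not constant on $\Omega_1$. Proposition \ref{Prop:move}(ii) gives $d'$, $z'$ and $\tau$, with $z'(\tau)$ not constant on $\Omega_1$. For $h\in\Gamma_K$, the commutator $h\tau h^{-1}\tau^{-1}$ lies in $\Gamma_{M_{d'}}$, and $z'$ takes on it the value $hz'(\tau)+z'(\tau)$. A nonconstant vector has at least six images under $A_6$, so $z'$ is large. We replace $d$ by $d'$.

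Let then $z_1$ be large, and choose $z_2\in\Sel_d^0$ outside $\langle b,z_1\rangle$. Work in a finite quotient of $\Gamma_{M_d}$ through which $\bar z_1$ and $\bar z_2$ factor. The kernels of $\bar z_2$ and $\bar z_1+\bar z_2$ are proper subgroups, so at least a quarter of the elements lie in neither. The kernel of $\bar z_1$ contains at most a quarter of the elements, and one of them is the identity. So some $\sigma$ lies in none of the three kernels, which means that $\bar z_1(\sigma)$ and $\bar z_2(\sigma)$ are linearly independent. Lemma \ref{Lem:linear}(ii) and Proposition \ref{Prop:move}(i) now lower $\dim\Sel_d$ by $2$. This contradiction proves the claim.

Thus $\Sel_d=\langle b,\delta_d\rangle$. Since $\delta_d$ comes from a rational point, $\dim\Sha(J_d)[2]\leq1$. The curve has a rational point, so the Cassels--Tate pairing is alternating \cite{PSt}. By $(\Sha)$ it is perfect on the $2$-primary part, and hence $\dim\Sha(J_d)[2]$ is even. So $\Sha(J_d)[2]=0$ and $b$ comes from $J_d(K)$. We conclude by (S1).\qed

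\section{Forms of rank four over $K(t)$}\label{Sec:line}

In this section we assume $(\Sha)$ and prove Theorem \ref{Thm:line}. Write the discriminant of $q$ as $af$, with $a\in K^*$ and $f$ monic and irreducible. Let $\alpha\in\Br K(t)[2]$ be attached to $q$ as in Section \ref{Sec:notation}. It is split by $\sqrt{af}$ over every $K_v(t)$.

\subsection{Reduction to block form}

\begin{lemma}\label{Lem:block}
There is a monic sextic $\psi\in K[t]$ with $\psi(0)=0$ such that, after pulling back by $\psi$ and adding to $\alpha$ a class $(af,h)$, the class $\alpha$ is unramified on $\P^1$ away from $f=0$, and its residue there is represented by an element $b$ with $(f,b)$ in block form.
\end{lemma}

\begin{proof}
Let $P$ be a closed point of $\A^1$ with $f(P)\neq0$. The residue of $\alpha$ at $P$ is everywhere locally a square in $K(P)(\sqrt{af(P)})$, so it is $1$ or $af(P)$. In the second case we remove it by adding $(af,h)$, with $h$ the minimal polynomial of $P$. So we may assume that $\alpha$ ramifies only at $f=0$ and at $\infty$. Pulling back by a sextic kills the residue at $\infty$. If $f\circ\psi$ is separable, then the new residue at a root $\theta$ is the old residue at $\psi(\theta)$. We take the fibres of $\psi$ as blocks.

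By Hilbert's irreducibility theorem, it remains to see that for generic $\psi$ the geometric Galois group of $f\circ\psi$ is the product of the symmetric groups of the blocks. Let $\lambda$ be a root of $f$, so that $\lambda\neq0$. The ordered roots of $\psi-\lambda$ are parametrised by the irreducible variety $x_1\cdots x_6=-\lambda$. So this polynomial has group $S_6$, and it is branched along an irreducible divisor, with a transposition as inertia. This divisor contains a polynomial $\psi=(t-\mu)^6+\lambda$, whose only critical value is $\lambda$. Thus different roots $\lambda$ give different divisors. The Galois group therefore contains a transposition supported on any given block, and with it the symmetric group of that block.
\end{proof}

Since $\psi$ fixes $0$ and $\infty$, we assume from now on that the conclusion of the lemma holds. It is invariant under $t\mapsto1/t$.

The class $\alpha(\infty)$ vanishes at every place where $a$ is a square. So it is split by $\sqrt a$, and equals $(a,c_0)$ for some $c_0\in K^*$. Add $(af,c_0)$ to $\alpha$, which multiplies $b$ by $c_0$. Now $\alpha$ and $\alpha_b$ have the same residues and both vanish at $\infty$. As $\Br\P^1_K=\Br K$, we get
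\begin{equation}\label{Eq:alpha}
\alpha=\alpha_b=\cores(b,t-\xi)=\cores(b,1-\xi/t).
\end{equation}

\subsection{Joining a point to its neighbours}

Let $N$ be the field attached to $(f,b)$. Let $S$ be any finite set of places, outside which all places are odd, $f$ is integral with separable reduction, and $a$ and the $b_\theta$ are units. Let $w\notin S$ be totally split in $N$.

\begin{proposition}\label{Prop:near}
There are constants $R_v$, $v\in S$, with the following property. Let $t_1\in K$ satisfy $|t_1|_v>R_v$ for $v\in S$, and $w(f(t_1))=1$. Then there is $d\in K^*$, with $-d/t_1$ a square at every $v\in S$, such that $q$ becomes isotropic under the substitution $t=t_1+du^2$.
\end{proposition}

\begin{proof}
Let $v\in S$. By \eqref{Eq:alpha} there is $R'_v$ such that $\alpha(P)=0$ for every closed point $P$ over $K_v$ with $|t(P)|_v>R'_v$. Choose $R_v>R_v'$ so large that $1-t(P)/t_1$ is a square in $K_v(P)$ whenever $|t(P)|_v\leq R_v'$ and $|t_1|_v>R_v$.

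Let $v\notin S$, and let $P$ be a closed point over $K_v$ with $f(P)\neq0$. If $t(P)$ is not integral then $\alpha_b(P)=0$, by \eqref{Eq:alpha}. If it is integral, then it is congruent to at most one root of $f$, and that root lies in $K_v(P)$. Hence:
\begin{quote}
$(*)$\quad $\alpha_b(P)\neq0$ if and only if $t(P)$ is integral and congruent to a root $\theta$, the valuation of $f(P)$ is odd, and $b_\theta$ is not a square in $K_v(P)$.
\end{quote}
The same holds with $b$ replaced by $bc$, for any $v$-adic unit $c\in K^*$.

\emph{Step 1: a constant $c$.} Let $\Sigma$ consist of $S$ and the places where $f(t_1)$ is not a unit. For $v\notin S$ with $v(f(t_1))>0$ put $c_v=b_\theta$, where $\theta\in K_v$ is the root congruent to $t_1$. For the other $v\in\Sigma$ put $c_v=1$. Let
\[
N_1=N\bigl(\sqrt a,\ \sqrt{t_1-\theta}:\theta\in\Omega\bigr).
\]
We check that $(c_v)$ has trivial Artin symbol in $\Gal(N_1/K)^{ab}$. Let $v\notin S$ with $v(f(t_1))>0$. If this valuation is even, $N_1$ is unramified at $v$. If it is odd, inertia is generated by the involution $\iota_\theta$ that changes the sign of $\sqrt{t_1-\theta}$ and fixes $N(\sqrt a)$ and the other square roots. The symbol of the unit $c_v$ is then the class of $\iota_\theta$ if $c_v$ is a nonsquare, and is trivial otherwise. By $(*)$ and the choice of the $R_v$, the places that contribute some $\iota_\theta$ are exactly those where $\alpha(t_1)\neq0$. Their number is even, by reciprocity. All the $\iota_\theta$ are conjugate, because $f$ is irreducible. So the product of the symbols is trivial.

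Lemma \ref{Lem:CFT} gives $c\in K^*$ and a place $\mathfrak q$ totally split in $N_1$. The class $(a,c)$ vanishes at every place, so
\[
\alpha_{bc}=\alpha+(af,c).
\]

\emph{Step 2: local splitting.} Put $d_v=-t_1$ if $v\in S$ or $v(t_1)<0$, put $d_{\mathfrak q}=c$, and put $d_v=1$ otherwise. We claim that $\alpha_{bc}$ is split over $K_v(t)$ by the square root of $F_v=d_v(t-t_1)af$. We apply Lemma \ref{Lem:Licht}. Let $P$ be a closed point at which $F_v(P)$ is a nonzero square.

If $v\in S$, then $\alpha_{bc}=\alpha$ over $K_v$, and we may assume that $|t(P)|_v\leq R_v'$. Then $d_v(t(P)-t_1)$ is a square, and so is $af(P)$. Hence $\alpha(P)=0$, as $\alpha$ is split by $\sqrt{af}$ over $K_v(t)$.

If $v\notin S\cup\{\mathfrak q\}$, suppose that $\alpha_{bc}(P)\neq0$. By $(*)$, $t(P)$ is integral and $f(P)$ has odd valuation. By $(*)$ and the choice of $c_v$, $t(P)$ is not congruent to $t_1$. So $d_v(t(P)-t_1)$ has even valuation, and $F_v(P)$ has odd valuation. This is a contradiction.

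If $v=\mathfrak q$, then $-1$, $a$, the $b_\theta$ and the $t_1-\theta$ are squares of units, and $\alpha_{bc}=(f,c)$. When $t(P)$ is not integral or is congruent to $t_1$, the value $f(P)$ is a square and we are done. Otherwise $t(P)-t_1$ is a unit, and $(f(P),c)=(t(P)-t_1,c)$ because $F_v(P)$ is a square. If $t(P)$ is congruent to a root, this unit is a square. If not, $f(P)$ is a unit, so $c$ has even valuation in $K_v(P)$. In both cases the symbol vanishes.

\emph{Step 3: descent.} Put $x=t-t_1$ and $g(x)=f(x+t_1)$. The pair $(g,bc)$ is in block form. The place $w$ is nodal for it, since $c_w$ is a square. Theorem \ref{Thm:twist}, applied with the local parameters $ad_v$, gives $d$ such that $-d/t_1$ is a square at $S$ and $\alpha_{bc}$ is split by $\sqrt{d(t-t_1)af}$. After the substitution $t=t_1+du^2$, the class $\alpha_{bc}$ is split by $\sqrt{af}$. Then so is $\alpha$, and $q$ is isotropic.
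\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:line}]
Apply Proposition \ref{Prop:near} first in the coordinate $1/t$. We obtain a finite set of places $S_0$ and nonempty open sets $\cU_v\subset K_v^*$, $v\in S_0$, with the following property. For every $t'\in K$ lying in all the $\cU_v$, there is a nonconstant $\phi_0$ with $\phi_0(\infty)=0$, $\phi_0(0)=t'$ and $\phi_0^*q$ isotropic.

Now apply the proposition in the coordinate $t$, with $S\supset S_0$. We obtain $\phi_\infty(u)=t_1+du^2$ with $\phi_\infty^*q$ isotropic. For $v\in S_0$, the set $\phi_\infty(K_v)$ consists of the $t$ for which $1-t/t_1$ is a square. It meets $\cU_v$ if we take $|t_1|_v$ large enough. By weak approximation there are infinitely many $u_0\in K$ such that $t'=\phi_\infty(u_0)$ lies in all the $\cU_v$. It remains to translate $u$ by $u_0$.
\end{proof}

\section{$R$-equivalence on quadric bundles}\label{Sec:main}

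Let $\pi:X\to\P^m$ be as in Theorem \ref{Thm:main}, and let $X^\circ=X\setminus\pi^{-1}(\Delta)$. At a point where $q$ has corank $j$, smoothness of $X$ means that the first derivatives of $q$, restricted to the kernel, have no common zero in $\P^{j-1}$. Derivatives along the stratum of corank $j$ restrict to zero, so this stratum has codimension at least $j$. It follows that $\Delta$ is reduced, that $Z$ has codimension at least $3$ in all cases, and that $\pi$ is smooth outside a subset of codimension at least $2$ in $X$.

\subsection{Local sections}

\begin{lemma}\label{Lem:open}
Let $k$ be a local field, $T$ a smooth $k$-variety, $\mathcal X\to T\times\P^1$ a quadric bundle of rank $r\geq4$, and $\tau\in T(k)$. Suppose that the generic fibre of $\mathcal X_\tau\to\P^1$ is smooth and has a $k(t)$-point, and that over each closed point the form has a nonsingular zero. Then $\mathcal X_{\tau'}\to\P^1$ has a section for all $\tau'\in T(k)$ near $\tau$.
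\end{lemma}

\begin{proof}
By Hensel's lemma and weak approximation on the generic fibre, there is a section $s$ through nonsingular points of all the degenerate fibres. In the generic fibre, $s$ is the origin of an open subset isomorphic to $\A^{r-2}$. Let $h\in k(t)^*$ vanish to high order under the degenerate fibres. The points $h(t)y$, for constant vectors $y$, define sections that agree with $s$ on those fibres. They sweep out a dense subset of $\mathcal X_\tau$. So for general $y\in k^{r-2}$ the normal bundle is generically generated by global sections, and its $H^1$ vanishes. The scheme of sections is smooth over $T$ at this point \cite[II.1]{Ko96}, and we conclude by the implicit function theorem.
\end{proof}

\begin{lemma}\label{Lem:good}
Let $v$ be odd, and let $\mathcal C$ be a flat projective $O_v$-scheme with generic fibre $\P^1$. Let $q$ be a generically nondegenerate form on a vector bundle of rank $r\geq4$ over $\mathcal C$. If $q$ has rank at least $3$ at every point of the special fibre, then it is isotropic over $K_v(t)$.
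\end{lemma}

\begin{proof}
A form of rank at least $3$ over a finite field has a nonsingular zero. By Hensel's lemma, $q$ is isotropic at every closed point of $\P^1$. For $r=4$ we conclude by Lemma \ref{Lem:Licht}.

Let $r\geq5$. By Springer's theorem we may pass to an unramified extension of large odd degree. By Lemma \ref{Lem:Gram}, four general sections of a globally generated twist of the bundle have Gram matrix of rank at least $3$ along the special fibre. After a small perturbation it is also generically nondegenerate, and the case $r=4$ applies.
\end{proof}

\subsection{Reduction to rank four over a line}

\begin{proposition}\label{Prop:curve}
Let $x_0,x_\infty\in X^\circ(K)$ be $R$-equivalent over every $K_v$. There is a nonconstant morphism $\gamma:\P^1\to\P^m$, with $\gamma(0)=\pi(x_0)$ and $\gamma(\infty)=\pi(x_\infty)$, such that $\gamma^*q$ is isotropic over every $K_v(t)$, and $\gamma^*\Delta$ is reduced, and irreducible if $r=4$.
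\end{proposition}

\begin{proof}
Let $T_0,T_\infty\in K^{m+1}$ represent $\pi(x_0),\pi(x_\infty)$. For even $l\geq2$, let $\Pi_l$ be the projective space of polynomial vectors
\[
\gamma(t)=\lambda_0T_0+A_1t+\dots+A_{l-1}t^{l-1}+\lambda_\infty T_\infty t^l .
\]
Let $S$ be a finite set of places, outside which all places are odd, $(\cE,q)$ extends to $\P^m_{O_v}$, and $T_0,T_\infty$ are primitive vectors that reduce outside $\Delta$. We choose open sets $\cU_v\subset\Pi_l(K_v)$ on which $\gamma^*q$ is isotropic, whenever $\gamma$ is a morphism of degree $l$.

\emph{Places outside $S$.} By Lemma \ref{Lem:good}, applied to the closure of the graph of $\gamma$, it is enough that $\gamma(P)$ reduce outside $Z$ for all closed points $P$. If $m\leq2$ then $Z=\emptyset$, and after enlarging $S$ we can take $\cU_v=\Pi_l(K_v)$.

Let $m\geq3$, and let $\hat Z\subset\A^{m+1}$ be the cone over $Z$, with the origin included. It has codimension at least $3$. Call a geometric point $\gamma$ of $\Pi_l$, or of its reduction, \emph{good} if:
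\begin{itemize}
\item $\gamma(t)\notin\hat Z$ for all $t\neq0,\infty$;
\item if $\lambda_0=0$, the affine line through $A_1$ with direction $T_0$ misses $\hat Z$;
\item if $\lambda_\infty=0$, the affine line through $A_{l-1}$ with direction $T_\infty$ misses $\hat Z$.
\end{itemize}
The points that are not good form a constructible set of codimension at least $2$ in $\Pi_l$. Let $\cU_v$ be the set of $\gamma$ with good reduction in this sense. For such $\gamma$ the point $\gamma(P)$ always reduces outside $Z$. This is clear if $t(P)$ is a unit. If $|t(P)|<1$, then $\gamma(P)$ reduces to $T_0$ when $\lambda_0$ is a unit, and to a point of the line spanned by $T_0$ and $A_1$ otherwise. The case $|t(P)|>1$ is symmetric. Finally, fix a good conic $T_0+At+T_\infty t^2$ over $K$, and enlarge $S$ so that its reductions outside $S$ are good. Substituting $t^{l/2}$ for $t$ shows that $\cU_v\neq\emptyset$ for all $v\notin S$ and all even $l$.

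\emph{Places in $S$.} There is $h_v:\P^1\to X$ over $K_v$ with $h_v(0)=x_0$, $h_v(\infty)=x_\infty$ and $h_v^*T_X$ ample. After composing with $t\mapsto t^2$, we can deform it with these two points fixed, so that it lies in the smooth locus of $\pi$ \cite[II.3.7]{Ko96}. Composing with further power maps, we arrange that all the $\pi h_v$ have the same even degree $l$. Lemma \ref{Lem:open} provides a suitable neighbourhood $\cU_v$ of $\pi h_v$, which we take to consist of morphisms of degree $l$.

For $t\neq0,\infty$ the map $\gamma\mapsto\gamma(t)$ is a linear surjection, and $T_0,T_\infty\notin\Delta$. So for generic $\gamma$ the divisor $\gamma^*\Delta$ is reduced, and it is irreducible if $\Delta$ is. Lemma \ref{Lem:approx} now gives the required $\gamma$.
\end{proof}

\begin{proposition}\label{Prop:subform}
Let $q$ be a form on a vector bundle $\cE$ of rank $r\geq5$ over $\P^1_K$, with reduced discriminant, which is isotropic over every $K_v(t)$. Then over $K(t)$ it has a subform that satisfies the hypotheses of Theorem \ref{Thm:line}.
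\end{proposition}

\begin{proof}
For large $l$, let $\Pi_l$ be the projective space of quadruples $\mathbf e=(e_1,\dots,e_4)$ of sections of $\cE(l)$. Let $\Pi_l'$ be the locus where the Gram matrix has rank at most $2$ at some point of $\P^1$. The form $q$ has rank at least $5$ outside a finite set, and at least $4$ everywhere. By Lemma \ref{Lem:Gram}, $\Pi_l'$ has codimension at least $2$, and the generic Gram determinant is an irreducible binary form. Its degree is even.

Fix $l_0$ and a line $\langle\mathbf e,\mathbf e'\rangle$ in $\Pi_{l_0}$ that misses $\Pi'_{l_0}$. Let $S$ be a finite set of places, outside which all places are odd and this remains true after reduction. For $v\notin S$, let $\cU_v\subset\Pi_l(K_v)$ be the set of quadruples whose reduced Gram matrix has rank at least $3$ everywhere. For every $l\geq l_0$ it contains $\mathbf e+t^{l-l_0}\mathbf e'$. By Lemma \ref{Lem:good}, its generically nondegenerate members are isotropic over $K_v(t)$.

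For $v\in S$, let $s$ be a nowhere vanishing isotropic section over $K_v$ of some twist of $\cE$. The total space of the quadric bundle is smooth, so $s$ is a nonsingular zero of $q$ at every point. For large $l$, let $e_1$ be $s$ times a power of the linear form that vanishes at $\infty$. Choose $e_2,e_3,e_4$ general, subject to $e_4(\infty)=s(\infty)$. The Gram matrix is then generically nondegenerate, and the scalar products of $s$ with $e_2$ and $e_3$ have no common zero. So the Gram form has the nonsingular zero $(1,0,0,0)$ over $\A^1$, and $(0,0,0,1)$ at $\infty$. Lemma \ref{Lem:open} gives a nonempty open set $\cU_v$ of quadruples with isotropic Gram form.

We fix one $l$ that is large enough for all $v\in S$, and apply Lemma \ref{Lem:approx}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}

\emph{Surjectivity.} We recall the usual argument that $X(K)$ is dense in $\prod_vX(K_v)$. Take local points $x_v\in X^\circ(K_v)$ for $v$ in a large finite set $S$. By Lemma \ref{Lem:approx}, there is a $K$-point of $\P^m\setminus\Delta$ that is close to $\pi(x_v)$ for $v\in S$ and reduces outside $Z$ at all other places. The fibre over it is an everywhere locally soluble quadric, so it has rational points close to the $x_v$. The local $R$-equivalence classes are open, and at almost all places there is only one. Hence \eqref{Eq:loc} is surjective, and the rational points with given local classes are Zariski dense.

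\emph{Injectivity on $X^\circ(K)$.} Let $x_0,x_\infty\in X^\circ(K)$ be $R$-equivalent over every $K_v$. Take $\gamma$ as in Proposition \ref{Prop:curve}. Apply Theorem \ref{Thm:line} to $\gamma^*q$ if $r=4$, in which case $\deg\Delta$ is even, and to the subform of Proposition \ref{Prop:subform} if $r\geq5$. Choose the common value $\phi_0(0)=\phi_\infty(0)$ outside $\gamma^{-1}(\Delta)$. Then $\gamma\phi_0$ and $\gamma\phi_\infty$ lift to $K$-morphisms $h_0,h_\infty:\P^1\to X$. Each of the pairs
\[
\{x_0,h_0(\infty)\},\qquad\{h_0(0),h_\infty(0)\},\qquad\{h_\infty(\infty),x_\infty\}
\]
lies in one smooth fibre of $\pi$. So $x_0$ and $x_\infty$ are $R$-equivalent.

\emph{Points on degenerate fibres.} It remains to show that every $x\in X(K)$ is $R$-equivalent to a point of $X^\circ(K)$. Choose a $K[[s]]$-point of $X$ centred at $x$, with generic point in $X^\circ$. After replacing $s$ by $s^2$, the pullback of $q$ to $K((s))$ is isomorphic to a constant form.

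Work in an affine chart around $\pi(x)$ whose hyperplane at infinity is not contained in $\Delta$. Let $\gamma_0$ be the truncation modulo $s^l$ of the projection of the arc, and put $\gamma=\gamma_0+s^lA$ with $A\in K^m$. For large $l$, the form $\gamma^*q$ is still isomorphic over $K((s))$ to a constant form. By the implicit function theorem, $\gamma$ lifts to a $K((s))$-point of $X$ centred at $x$. By Hilbert's irreducibility theorem we can choose $A$ so that, away from $s=0$, the divisor $\gamma^*\Delta$ is reduced, and irreducible if $r=4$.

Modify $\gamma^*\cE$ at $s=0$ so that the form becomes nondegenerate there. We get a quadric bundle $X'\to\P^1$ that satisfies the hypotheses of the theorem, with a rational map $X'\dashrightarrow X$ defined away from $s=0$. Our $K((s))$-point specialises to a point $x'\in X'(K)$ on a smooth fibre. By the two previous steps applied to $X'$, this point is $R$-equivalent to a point $x''$ on a smooth fibre with $s\neq0$. Resolve the rational map, and use the birational invariance of $R$-equivalence. It follows that $x$ is $R$-equivalent to the image of $x''$, which lies in $X^\circ(K)$.\qed

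\begin{proof}[Proof of Corollary \ref{Cor:examples}]
Case (i) is immediate. In case (ii), the rational point is a nonsingular zero of every member of the pencil. Splitting off the resulting hyperbolic plane gives a quadric bundle of rank $n-1$ over $\P^1$ that is birational to $X$ \cite{CTSSD}. Its discriminant is that of the pencil, which is reduced. In case (iii), the blow-up of the plane is a smooth quadric bundle of rank $4$ over $\P^2$, and $Z=\emptyset$ because the discriminant is smooth.
\end{proof}

\appendix

\section{Elementary lemmas}\label{App:A}

\begin{lemma}\label{Lem:linear}
Consider $6\times6$ matrices over $\F_2$.
\begin{enumerate}
\item[(i)] The matrices $h-1$, $h\in A_6$, span the space of matrices with zero row and column sums.
\item[(ii)] If $u_1,u_2\in\F_2^6$ are independent, there is an invertible $A$ with $A\one=A^T\one$, such that $B=A^{-1}+(A^T)^{-1}$ has rank $2$ and $u_1^TBu_2=1$.
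\item[(iii)] If $u\neq0$, there is an invertible symmetric $A$ with $A^{-1}u\notin\{0,\one\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E_{ij}=(e_i+e_j)(e_i+e_j)^T$, which is the transposition $(ij)$ minus $1$. The span contains $E_{ij}+E_{kl}$ for disjoint pairs, and hence for all pairs. It also contains $E_{12}+E_{23}+E_{13}=h+h^2$, where $h=(123)$. So it contains $E_{12}$. Being stable under left and right multiplication by $A_6$, it contains every $(e_i+e_j)(e_k+e_l)^T$. These matrices span the space in question.

(ii) Choose $y\notin\langle u_1,u_2\rangle$ with $|y|=1$. The vectors $u_i'=u_i+|u_i|y$ are independent and of even weight. Complete them to a basis $u'_1,\dots,u'_5$ of the even weight vectors. Consider the bilinear form whose matrix in the basis $y,u_1',\dots,u_5'$ is the identity with one extra $1$, in position $(u_1',u_2')$. Let $C$ be its matrix in the standard basis. Then $Cy=C^Ty=\one$, and $A=C^{-1}$ has the required properties.

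(iii) If $u\neq\one$, take the identity. If $u=\one$, take $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)\oplus I_4$.
\end{proof}

\begin{lemma}\label{Lem:Gram}
Let $V$ carry a quadratic form of rank $r$ over an algebraically closed field of characteristic not $2$. The quadruples in $V^4$ whose Gram matrix has rank at most $2$ form a subset of codimension at least $2$ if $r\geq3$, and at least $3$ if $r\geq5$. If $r\geq5$ and the characteristic is $0$, the Gram determinant is an irreducible polynomial.
\end{lemma}

\begin{proof}
We may assume that the form is nondegenerate. For $r=3$ the condition says that the four vectors do not span $V$, which has codimension $2$. Let $r\geq4$. Choosing a plane in the radical of the Gram matrix takes $4$ parameters. Once it is chosen, we may assume that the first two vectors are orthogonal to all four. They span a totally isotropic subspace of dimension $0$, $1$ or $2$, and these cases have codimension $2r$, $r+2$ and $7$. So the codimension is at least $\min(2r-4,r-2,3)$.

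For $r\geq5$, any factor of the Gram determinant is invariant under $SO(V)$, and is therefore a polynomial in the entries of the Gram matrix. The determinant of the generic symmetric matrix is irreducible.
\end{proof}

\begin{lemma}\label{Lem:approx}
Let $\Pi$ be a projective space over $K$, and let $\Pi'\subset\Pi$ be closed of codimension at least $2$. For each place $v$, let $\cU_v\subset\Pi(K_v)$ be open and nonempty. Suppose that, for almost all $v$, $\cU_v$ contains every point that reduces outside $\Pi'$. Then every Hilbert subset of $\Pi(K)$ has a point that lies in all the $\cU_v$.
\end{lemma}

\begin{proof}
Take a point $P\notin\Pi'$ in the Hilbert set. Let $S$ be a finite set of places outside which the hypothesis on $\cU_v$ holds and $P$ reduces outside $\Pi'$. By weak approximation there is a rational point $Q\neq P$, lying in $\cU_v$ for $v\in S$, such that the line $PQ$ misses $\Pi'$. The reductions of this line meet those of $\Pi'$ only at a finite set of places $S'$. Since it contains $P$, the Hilbert set induces a Hilbert subset of the line. Such subsets satisfy weak approximation \cite{Ek}. Choose in it a point close to $Q$ at $S$ and close to $P$ at $S'\setminus S$.
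\end{proof}

\section{Other works}\label{App:B}

The counterpart of Question \ref{Q} for zero-cycles on quadric bundles over curves was studied by Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk93} and by Parimala and Suresh \cite{PSu}. Their finiteness theorems do not produce rational curves. Massarenti \cite{Ma} constructs rational multisections of quadric bundles by geometric means, under numerical restrictions on the bundle.

Descent along the ramified double cover of a Kummer variety goes back to Skorobogatov and Swinnerton-Dyer \cite{SSD}, and was developed by Harpaz and Skorobogatov \cite{HS}. From these papers we take the plan of shrinking a Selmer group by twisting and finishing with the Cassels--Tate pairing. The comparison of Selmer groups through their local conditions follows Mazur and Rubin \cite{MR}. Harpaz \cite{Ha} treats rational $2$-torsion by a second descent. The pigeonhole argument of Lemma \ref{Lem:pair} is Shafarevich's, and it also plays a part in Demeio's proof of solvable descent \cite{De2}. The idea of killing an element of $\Sha[2]$ on a fibre product of two double covers of the line is due to Bruin \cite{Br} and to Bruin and Flynn \cite{BF}.

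Our proof uses the irreducibility of the discriminant in Lemma \ref{Lem:adm}(ii), among other places. If $L$ is not a field, the components of $b$ are squares wherever $b$ is, and twisting at admissible primes does not remove them from the Selmer group. This leaves the following open.

\begin{question}
Let $X\to\P^1_K$ be a smooth quadric bundle of rank $4$ with reducible discriminant. Is the map \eqref{Eq:loc} injective?
\end{question}

\end{document}
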